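\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Lop{{\mathcal L}}
\def\CM{{\mathcal C_M}}
\def\W{{\mathcal W}}
\def\d{{\,\rm d}}
\def\e{{\rm e}}
\def\la{\langle}
\def\ra{\rangle}
\def\ve{{\varepsilon}}
\def\A{{\bf A}}

\title{Optimal partial regularity after blow-up\\ for the supercritical Fujita equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how singular a nonnegative solution of
\[
u_t-\Delta u=u^p,\qquad p\geq\frac{n+2}{n-2},
\]
can be when it is continued past its blow-up time. We prove that, before complete blow-up, the singular set of the minimal continuation has parabolic Hausdorff dimension at most $n-\lceil m\rceil$, where $m=2\frac{p+1}{p-1}$. No symmetry is assumed. This lowers the known bound by at least two and is optimal whenever $m$ is not an integer. In particular, for $n=3$ and $n=4$ the continuation is classical at almost every time, and for $n=3$ its singular set has dimension zero.
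\end{abstract}

\noindent\emph{Keywords:} Fujita equation, continuation after blow-up, partial regularity, Liouville theorem, Rellich-Pohozaev identity

\section{Introduction}
Our subject is the behaviour after blow-up of nonnegative solutions of the Fujita equation
\begin{equation}\label{eq:F}
u_t-\Delta u=u^p\quad\mbox{in}\quad\Omega\times(0,T).
\end{equation}
The domain $\Omega$ is either $\R^n$ or is smooth and bounded, in which case $u=0$ on $\partial\Omega$. Throughout, $n\geq3$ and $p\geq p_S(n)$, where $p_S(k)=\frac{k+2}{k-2}$ for $k\geq 3$ and $p_S(k)=\infty$ for $k\leq2$.

Self-similar singularities of \eqref{eq:F} which depend on $k$ space variables are described by the semilinear Ornstein-Uhlenbeck equation
\begin{equation}\label{eq:OU}
\Delta w-\frac12\la y,\nabla w\ra-\frac{1}{p-1}w+w^p=0\quad\mbox{on}\quad\R^k.
\end{equation}
For $p\leq p_S(k)$ its bounded solutions are constant. This is the Liouville theorem of Giga and Kohn \cite{GK85}, which Fabisiak and Sier\.z\k{e}ga \cite{FS} extended to every smaller coefficient of the linear term. Above $p_S(k)$ nonconstant profiles appear \cite{BQ}, and they change the nature of blow-up. Galaktionov and V\'azquez \cite{GV} used them to build \emph{peaking solutions}, which become infinite at one point of space-time and are smooth afterwards.

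There is a canonical way to continue a solution. Given a bounded datum $g\geq0$, let $u_\lambda$ be the classical solution with datum $\lambda g$ and let $T(\lambda)$ be its existence time. Set
\[
T_c=\lim_{\lambda\uparrow1}T(\lambda),\qquad u=\lim_{\lambda\uparrow1}u_\lambda\quad\mbox{in}\quad\Omega\times(0,T_c).
\]
The function $u$ is the \emph{minimal continuation}, or \emph{proper solution}, and $T_c\geq T(1)$ is the time of \emph{complete blow-up}; see \cite{BC,GV} and \cite[Section 27]{QS}. The threshold solutions of Ni, Sacks and Tavantzis \cite{NST}, which separate global existence from blow-up, are of this form with $T_c=\infty$. The \emph{singular set} $S$ consists of the points in no neighbourhood of which $u$ is bounded. The basic questions are how large $S$ can be and whether $u$ becomes classical again soon after $T(1)$. Set
\[
m=2\,\frac{p+1}{p-1},\qquad d=n-\lceil m\rceil .
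\]
Since $p\geq p_S(k)$ means $k\geq m$, a noninteger $m$ makes $\lceil m\rceil$ the first dimension in which the Liouville theorem for \eqref{eq:OU} fails. A peaking solution in that dimension, regarded as a function on $\R^n$, is singular on a $d$-dimensional plane at one instant. One would like to know that no larger singular set can occur. Two kinds of results are available.

\subsection{Radial solutions \cite{GV,FMP,MM}}
\emph{For radially nonincreasing solutions in a ball and supercritical $p$ below the Joseph-Lundgren exponent, the minimal continuation is regular immediately after an incomplete blow-up.}

\noindent This is due to Fila, Matano and Pol\'a\v{c}ik \cite{FMP}; see \cite{MM} for further radial results. The radial theory rests on counting intersections, a tool which is lost without symmetry.

\subsection{General solutions \cite{CDZ,BS,WW,WWW}}
\emph{The singular set has parabolic Hausdorff dimension at most $n+2-m$. If $m\notin\N$, then at each fixed time the singular points which are not of ODE type form a set of dimension at most $d$.}

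\noindent The first statement goes back to Chou, Du and Zheng \cite{CDZ}. The second comes from the dimension reduction of Wang and Wei \cite{WW} and of Wang, Wei and Wu \cite{WWW}. A time interval has parabolic dimension $2\leq n+2-m$. Hence, even for $n=3$, these results allow $u$ to stay singular during a whole interval after $T(1)$. In the class of suitable weak solutions used in \cite{WW,WWW} singularities do persist, and the dimension $d+2$ is attained by singular steady states.

We show that minimality removes exactly these two extra dimensions. The result is local and uses only the fact that $u$ is approximated by classical solutions from below.

\subsection{The Partial Regularity Theorem}
\emph{Let $n\geq3$ and $p\geq p_S(n)$. Let $(u_j)$ be a nondecreasing sequence of nonnegative classical solutions of $u_t-\Delta u=u^p$ in an open subset of $\R^{n+1}$, and suppose that its limit $u$ belongs to $L^{p+1}_{loc}$. Then $u$ is a classical solution outside a relatively closed set $S$ whose parabolic Hausdorff dimension is at most $d=n-\lceil m\rceil$.}

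\subsection{Corollary for the minimal continuation}
\emph{Let $u$ be the minimal continuation of a solution of \eqref{eq:F} with a bounded nonnegative datum. Its singular set $S\subset\Omega\times(0,T_c)$ has parabolic dimension at most $d$, and the projection $\mathcal T$ of $S$ to the time axis has Hausdorff dimension at most $d/2$. In particular:}
\begin{enumerate}[a)]
\item \emph{if $n\leq4$ or $p<\frac{n}{n-4}$, then $u$ is classical near $\Omega\times\{t\}$ for almost every $t<T_c$;}
\item \emph{if $n=3$ or $p<\frac{n+1}{n-3}$, then $S$ and $\mathcal T$ have dimension zero.}
\end{enumerate}
\emph{If $\Omega=\R^n$ and the datum is continuous and vanishes at infinity, then $\mathcal T$ is closed in $(0,T_c)$ and $\|u(t)\|_\infty$ is locally bounded on its complement.}

\medskip
The bound $d$ is attained for every noninteger $m$, as we check in the Discussion. To our knowledge, a) is the first result giving regularity at almost all times up to $T_c$ without symmetry.

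Several of our tools are borrowed. The splitting argument follows White \cite{White}, and the covering scheme is the quantitative stratification of Cheeger, Haslhofer and Naber \cite{CHN}. Concentration of energy is treated in the spirit of Lin \cite{Lin} and of \cite{WW}. Positive solutions of linear heat equations are turned into Hardy-type inequalities as in \cite{CM}, and such inequalities are tested with powers of the solution as in \cite{CR,Farina}. Studying singularities through a second solution lying on one side of the first is a familiar idea for minimal surfaces and mean curvature flow \cite{HS,CCMS}. What we add is the use of the gap $u-u_j$ to limit the number of scales at which a singularity can persist in time.

The Preliminaries contain the notation, the classical energy estimates and an outline of the argument. Section 3 deduces the theorem from four propositions, which are proved in Section 4. The Discussion deals with optimality and with what remains open. The energy estimates are proved in the Appendix.

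\section{Preliminaries}
\subsection{Notational conventions}
Points of space-time are written $X=(x,t)$. Distances, diameters and dimensions refer to the metric $\max(|x-x'|,|t-t'|^{1/2})$. Its open balls are the cylinders
\[
Q_r(X)=B_r(x)\times(t-r^2,t+r^2),\qquad Q_r=Q_r(0).
\]
We put $\alpha=\frac{2}{p-1}$ and record that
\[
(p+1)\alpha=m,\qquad 2p\alpha=m+2,\qquad \frac12-\frac1{p+1}=\frac1m .
\]

A \emph{solution} is a nonnegative classical solution of $v_t-\Delta v=v^p$. The rescaling
\[
v^{X,r}(x',t')=r^\alpha v(x+rx',t+r^2t')
\]
preserves solutions. We write $\CM$ for the class of solutions in $Q_{10}$ with $\int_{Q_{10}}v^{p+1}\leq M$. Positive constants $c,C$ may depend on $n,p,M$; other dependencies are indicated.

The \emph{regularity scale} $r_v(X)$ is the supremum of those $r$ for which $v$ is defined and bounded by $r^{-\alpha}$ in $Q_r(X)$. It is a $1$-Lipschitz function of $X$.

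Let $\rho(y)=(4\pi)^{-n/2}\e^{-|y|^2/4}$ and $\Lop=\Delta-\frac12\la y,\nabla\ra=\rho^{-1}\nabla\cdot(\rho\nabla)$. In the similarity variables about $X_0=(x_0,t_0)$, the function
\[
w(y,s)=\e^{-\alpha s/2}\,v\big(x_0+\e^{-s/2}y,\,t_0-\e^{-s}\big)\quad\mbox{solves}\quad w_s=\Lop w-\frac\alpha2w+w^p .
\]
Moreover $w_s=-\frac12\e^{-\alpha s/2}\Lambda_{X_0}v$, where
\[
\Lambda_{X_0}v=\la x-x_0,\nabla v\ra+2(t-t_0)v_t+\alpha v .
\]
The failure of self-similarity about $X_0$ is measured by
\[
\W_{X_0}(s)=\int_{|y|<\e^{s/2}}w_s^2\,\rho\d y\quad\mbox{for }s\geq0,\qquad \W_{X_0}(s)=0\quad\mbox{for }s<0 .
\]

\subsection{The Giga \& Kohn estimates and blow-up sequences}
The first lemma is a local form of known consequences of the monotonicity formula \cite{GK85,GK87,CDZ,WW}. It is proved in the Appendix.

\begin{lem}\label{GK}
There are constants $C,\ve_0>0$ and $c_0\in(0,1)$ such that for all $v\in\CM$, $X=(x,t)\in Q_2$ and $0<r\leq1$:
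\begin{enumerate}[a)]
\item $\displaystyle\int_{Q_r(X)}\big(v^{p+1}+|\nabla v|^2+r^2v_t^2\big)\leq Cr^{n+2-m}$;
\item $\displaystyle\int_0^\infty\W_X(s)\d s\leq C$;
\item if $\displaystyle\int_{B_r(x)\times(t-r^2,\,t-c_0^2r^2)}v^{p+1}\leq\ve_0r^{n+2-m}$, then $r_v(X)\geq c_0r$.
\end{enumerate}
\end{lem}

A \emph{blow-up sequence} is a sequence $v_i=\tilde v_i^{X_i,r_i}$ with $\tilde v_i\in\CM$, $X_i\in Q_1$ and $r_i\to0$. Parts a) and c) of Lemma \ref{GK} are scale invariant, so they hold for $v_i$ on any fixed cylinder once $i$ is large. We always pass to a subsequence along which $v_i\to V$ in $L^2_{loc}(\R^{n+1})$, the measures $v_i^{p+1}\d x\d t$ converge weakly to a measure $\beta$, and $\min(r_{v_i},1)$ converges locally uniformly. The \emph{concentration set} is the closed set
\[
\Sigma=\{X:\ r_{v_i}(X)\to0\}.
\]
We call $X_0$ a \emph{centre} of the sequence if $\Lambda_{X_0}v_i\to0$ in $L^2_{loc}(\{t<t_0\})$.

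\begin{lem}\label{limits}
Every blow-up sequence has the following properties.
\begin{enumerate}[a)]
\item $\beta(Q_r(X))+\int_{Q_r(X)}\big(V^{p+1}+r^2V_t^2\big)\leq Cr^{n+2-m}$ for all $X$ and $r$.
\item If $X\in\Sigma$, then $\beta(Q_r(X))\geq\ve_0r^{n+2-m}$ for all $r$. Outside $\Sigma$ the function $V$ is locally bounded and $\beta=V^{p+1}\d x\d t$. In particular, $\Sigma$ is determined by $\beta$.
\item If $\beta=0$ in $\{t<0\}$, then $r_{v_i}(0)\to\infty$.
\item Let $L\subset\R^n$ be a linear subspace and let $\gamma$ be a continuous curve in $\R^n$ defined on an open interval. Suppose that $\Sigma$ contains $\Gamma=\{(\gamma(t)+\xi,t):\xi\in L\}$. If $q\geq p+1$ and $v_i$ is bounded in $L^q$ near some point of $\Gamma$, then $\dim L\leq n-\alpha q$. In particular, $\dim L\leq n-m$ always holds.
\end{enumerate}
\end{lem}

\begin{proof}
Part a) is the limit of Lemma \ref{GK}a). The lower bound in b) follows from Lemma \ref{GK}c), and near a point outside $\Sigma$ the $v_i$ are uniformly bounded. For c), Lemma \ref{GK}c) gives $r_{v_i}(0)\geq c_0R$ for every $R$ and all large $i$.

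In d), a fixed neighbourhood of the given point contains at least $c'r^{-\dim L-2}$ disjoint cylinders of radius $r$ centred on $\Gamma$, with $c'>0$ independent of small $r$. By b) and H\"older's inequality, on each of them $\liminf_i\int v_i^q\geq cr^{n+2-\alpha q}$. Hence $r^{n-\alpha q-\dim L}$ stays bounded as $r\to0$.
\end{proof}

\subsection*{The scheme of the proof}
By Lemma \ref{GK}b), a solution is nearly self-similar about a given point at all but boundedly many scales. At such a scale the nearby singular points are arranged in one of two ways.
\begin{itemize}
\item They have almost the same time coordinate. Then they lie near a plane of dimension at most $d$, because of a Liouville property in fewer than $m$ variables.
\item They are spread out in time. Then the solution is nearly stationary, and they lie near the product of a plane and a time interval. This is the source of the two extra dimensions.
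\end{itemize}
Both assertions are contained in Proposition \ref{split}.

We then exploit the gap $D=u-u_j$, which is a nonnegative supersolution of the equation linearised at $u_j$. If $D$ grows only by a bounded factor from one scale to the next, then $u_j$ is bounded in $L^q$ for all $q<2p$ (Proposition \ref{integr}). Since $2p\alpha=m+2$, this lowers the dimension of a stationary configuration by exactly two. On the other hand $D\leq u$, so $D$ can grow by a large factor only at a small proportion of scales, provided that it is not extremely small at the regularity scale of $u_j$. This gives a covering estimate (Proposition \ref{cover}).

Finally, $D$ can be extremely small at that scale only if $m$ is an integer and the energy concentrates. In that case we show, by a Rellich-Pohozaev identity, that $u_j$ must dissipate energy nearby (Proposition \ref{sheet}), and the total dissipation is bounded.

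\section{The Partial Regularity Theorem}
The proof uses the following four propositions.

\begin{prop}\label{split}
Let $(v_i)$ be a blow-up sequence.
\begin{enumerate}[a)]
\item If $X_0$ is a centre, then in $\{t<t_0\}$
\begin{equation}\label{homog}
\Lambda_{X_0}V=0,\qquad\big(\la x-x_0,\nabla\ra+2(t-t_0)\partial_t+m\big)\beta=0,
\end{equation}
and $\Sigma\cap\{t<t_0\}$ is invariant under parabolic dilations about $X_0$. If $\partial_tv_i\to0$ in $L^2_{loc}(\R^{n+1})$, then $V$, $\beta$ and $\Sigma$ are invariant under translations in time.
\item Let $G\subset\Sigma\cap\{t\leq0\}$ be a set of centres with $0\in G$, and let $L$ be the span of $\{x:(x,t)\in G\}$. Then $\dim L\leq d$. If $G\not\subset\{t=0\}$, then $L\times(-\infty,0)\subset\Sigma$.
\end{enumerate}
\end{prop}

\begin{prop}\label{integr}
Let $v$ be a solution in $Q_1$ and let $D\in C^{2,1}(Q_1)$ satisfy
\[
D\geq1,\qquad D_t-\Delta D\geq pv^{p-1}D,\qquad\int_{Q_1}\big(D+v^{p+1}+v_t^2\big)\leq K.
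\]
Then $\int_{Q_{1/2}}v^q\leq C(n,p,q,K)$ for every $q\in[p+1,2p)$.
\end{prop}

\begin{prop}\label{cover}
Let $\theta>0$, $0<r\leq\frac12$, and let $v\leq\bar v$ belong to $\CM$. Then
\begin{enumerate}[a)]
\item the set $\{X\in Q_1:\ r_v(X)\leq r\}$ can be covered by $C(\theta)r^{-d-2-\theta}$ cylinders of radius $r$;
\item the set $\big\{X\in Q_1:\ r_v(X)\leq r,\ \int_{Q_r(X)}(\bar v-v)>r^{n+3}\big\}$ can be covered by $C(\theta)r^{-d-\theta}$ cylinders of radius $r$.
\end{enumerate}
\end{prop}

\begin{prop}\label{sheet}
Let $v_i\leq\bar v_i$ be two blow-up sequences and let the origin be a centre of $(\bar v_i)$. Suppose that $v_i\to0$ and $\partial_tv_i\to0$ in $L^2_{loc}(\R^{n+1})$. Then the limit objects of $(v_i)$ satisfy $\beta=0$ or $0\in\Sigma$.
\end{prop}

\begin{proof}[Proof of the Partial Regularity Theorem]
Let $S$ be the set of points in no neighbourhood of which $u$ is bounded. It is relatively closed, and $u$ is a classical solution outside $S$ by interior parabolic estimates. After a translation and a rescaling we may assume that all $u_j$ belong to $\CM$, with $M=\int_{Q_{10}}u^{p+1}$. It suffices to bound the dimension of $S\cap Q_1$. Write $r_j=r_{u_j}$. These functions are positive, and $r_j(X)\to0$ for $X\in S$.

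Fix $\theta>0$. For $r\in\{\frac12,\frac14,\frac18,\dots\}$ define
\begin{align*}
A_j(r)&=\Big\{X\in Q_1:\ r_j(X)\leq r,\ \int_{Q_r(X)}(u-u_j)>r^{n+3}\Big\},\\
B_j(r)&=\Big\{X\in Q_1:\ \int_{Q_r(X)}|\partial_tu_j|^2>r^{n-m+\theta}\Big\}\quad\mbox{if }m\in\N,
\end{align*}
and put $B_j(r)=\emptyset$ if $m\notin\N$. Let $F_j(\ve)$ be the union of the sets $A_j(r)\cup B_j(r)$ over dyadic $r\leq\ve$. We claim that for every $\ve>0$
\begin{equation}\label{claim}
\mbox{each }X\in S\cap Q_1\mbox{ belongs to }F_j(\ve)\mbox{ for all large }j.
\end{equation}

Let us first see that \eqref{claim} implies the theorem. Suppose that $S\cap Q_1$ has dimension larger than $d+2\theta$. Frostman's lemma for compact metric spaces \cite[Theorem 8.17]{Mattila} gives a nonzero finite measure $\nu$, carried by $S\cap Q_1$, with $\nu(Q_r(X))\leq r^{d+2\theta}$ for all $X$ and $r$.

The set $A_j(r)$ is the increasing union, over $k\geq j$, of the sets in Proposition \ref{cover}b) with $v=u_j$ and $\bar v=u_k$. Hence $\nu(A_j(r))\leq C(\theta)r^\theta$. If $m\in\N$, then $d=n-m$. As $\int_{Q_2}|\partial_tu_j|^2\leq C$ by Lemma \ref{GK}a), a $2r$-separated subset of $B_j(r)$ has at most $Cr^{-d-\theta}$ points. Hence $\nu(B_j(r))\leq C(\theta)r^\theta$ as well. Summing over $r$ we get $\nu(F_j(\ve))\leq C(\theta)\ve^\theta$ for all $j$. By \eqref{claim} and Fatou's lemma, $\nu(S\cap Q_1)\leq C(\theta)\ve^\theta$ for every $\ve$, which is impossible. Since $\theta$ is arbitrary, the dimension is at most $d$.

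It remains to prove \eqref{claim}. Suppose that $X\in S\cap Q_1$ lies outside $F_j(\ve)$ for infinitely many $j$, and consider only these indices. Put $\ell_j=r_j(X)\to0$ and $s_j=-2\log\ell_j$.

Let $\W^k_X$ be the function $\W_X$ associated with $u_k$. By Lemma \ref{GK}b), a subsequence of the measures $\W_X^k(s)\d s$ converges vaguely to a finite measure $\omega$. We can therefore choose $k(j)\geq j$ with
\[
\int_{s_j/2}^{2s_j}\W_X^{k(j)}(s)\d s\leq\omega\big([s_j/2,\infty)\big)+\frac1j\longrightarrow0 .
\]
Then $v_j=u_j^{X,\ell_j}$ and $\bar v_j=u_{k(j)}^{X,\ell_j}$ are blow-up sequences, $v_j\leq\bar v_j$, and the origin is a centre of $(\bar v_j)$. Let $V,\beta,\Sigma$ be the limit objects of $(v_j)$. Since $r_{v_j}(0)=1$, the definition of $\Sigma$ and Lemma \ref{limits}c) give
\begin{equation}\label{nontrivial}
0\notin\Sigma,\qquad\beta\neq0\ \mbox{ in }\{t<0\}.
\end{equation}

Given $R\geq1$, take a dyadic $r\in[R\ell_j,2R\ell_j)$. For large $j$ we have $r\leq\ve$, so $X\notin A_j(r)$ and
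\[
\int_{Q_R}(\bar v_j-v_j)\leq\ell_j^{\alpha-n-2}r^{n+3}\longrightarrow0 .
\]
Thus $\bar v_j\to V$ too, and $V$ is self-similar in $\{t<0\}$ by Proposition \ref{split}a). As $V\leq1$ in $Q_1$, we find that $V(x,t)=\sigma^\alpha V(\sigma x,\sigma^2t)\to0$ as $\sigma\to0$. Hence $V=0$ in $\{t<0\}$.

\subsubsection*{Case of $m\notin\N$:}
Fix $R$. By Lemma \ref{GK}a), for large $j$ the functions $v_j^{0,R}$ belong to $\mathcal C_{M'}$ with $M'$ independent of $j$. If a solution $v$ exceeds $r^{-\alpha}$ at a point, then $r_v\leq r$ there. So Proposition \ref{cover}a) gives, for every $\theta'>0$ and $r\leq\frac12$,
\[
\big|\{v_j^{0,R}>r^{-\alpha}\}\cap Q_1\big|\leq C(\theta')\,r^{\lceil m\rceil-\theta'} .
\]
Therefore $v_j$ is bounded in $L^q(Q_R)$ whenever $\alpha q<\lceil m\rceil$. Since $\alpha(p+1)=m<\lceil m\rceil$, we may take $q>p+1$. It follows that $v_j\to V$ in $L^{p+1}_{loc}$. Thus $\beta=0$ in $\{t<0\}$, contrary to \eqref{nontrivial}.

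\subsubsection*{Case of $m\in\N$:}
With $R$ and $r$ as above we also have $X\notin B_j(r)$, whence
\[
\int_{Q_R}|\partial_tv_j|^2\leq\ell_j^{m-n}r^{n-m+\theta}\longrightarrow0 .
\]
So $V$ does not depend on time and vanishes identically. Proposition \ref{sheet} now contradicts \eqref{nontrivial}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Take $u_j=u_{\lambda_j}$ with $\lambda_j\uparrow1$. Fix $T'<T''<T_c$ and a small $t_1>0$ with $3t_1<T(1)$. For large $j$ the solutions $u_j$ exist up to time $T''$. They are uniformly bounded on $[0,3t_1]$, and $\nabla u_j(t_1)$ is uniformly bounded.

Let $\Omega$ be bounded. The energy $E=\int_\Omega\big(\frac12|\nabla u_j|^2-\frac{1}{p+1}u_j^{p+1}\big)$ is nonincreasing, so for $t\geq t_1$ the function $I=\int_\Omega u_j^2$ satisfies
\[
\frac12I'=-2E+\frac{p-1}{p+1}\int_\Omega u_j^{p+1}\geq-C+cI^{\frac{p+1}2},
\]
with constants independent of $j$. As $I$ is finite up to $T''$, the value $I(T')$ is bounded uniformly in $j$. Integrating the identity we bound $\int_{t_1}^{T'}\int_\Omega u_j^{p+1}$.

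Let $\Omega=\R^n$. We use \eqref{A.3} from the Appendix with $\zeta\equiv1$, with a base point $(x_0,t_0)$, $2t_1\leq t_0\leq T''$, and with $t_0-\e^{-\sigma}=t_1$. This bounds the integral of $u_j^{p+1}$ over the cylinders of a fixed small radius centred in $\R^n\times[3t_1,T']$, uniformly in $j$ and in the cylinder.

In both cases $u\in L^{p+1}_{loc}$ and the theorem applies. A cylinder of radius $r$ projects onto a time interval of length $2r^2$, which gives the bound for $\mathcal T$. In a) we have $m>n-2$, so $d\leq1$. In b) we have $m>n-1$, so $d=0$.

Finally, let the datum be continuous and vanish at infinity. Then $u_j(t_1)$ and $\nabla u_j(t_1)$ tend to zero at infinity uniformly in $j$. Hence the quantity $\mathcal E$ in \eqref{A.3}, and with it the above integrals, tend to zero as $|x_0|\to\infty$. By Lemma \ref{GK}c), $u$ is bounded in $\{|x|\geq R\}\times[0,T']$ for some $R$. So $S\cap\{t\leq T'\}$ is compact, and the last assertion follows.
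\end{proof}

\section{Proofs of Propositions \ref{split} through \ref{sheet}}

\begin{proof}[Proof of Proposition \ref{split}]
a) Let $w$ be a solution written in the similarity variables about $X_0$, and let $\chi(y,s)$ be smooth with compact support. Testing the equation with $w\chi\rho$ and with $w_s\chi\rho$ we obtain
\begin{align*}
\iint\big(|\nabla w|^2-w^{p+1}\big)\chi\rho&=\frac12\iint w^2(\chi_s+\Lop\chi-\alpha\chi)\rho,\\
\iint\Big(\frac12|\nabla w|^2+\frac\alpha4w^2-\frac{w^{p+1}}{p+1}\Big)\chi_s\rho&=\iint w_s\big(w_s\chi+\la\nabla w,\nabla\chi\ra\big)\rho .
\end{align*}
Replace $\chi$ by $\chi_s$ in the first identity and subtract half of the result from the second. After an integration by parts in $s$ this gives
\begin{equation}\label{ws}
\frac1m\iint w^{p+1}\chi_s\rho=\iint w_s\Big(w_s\chi+\la\nabla w,\nabla\chi\ra+\frac12w(\chi_s+\Lop\chi)\Big)\rho .
\end{equation}
Along our sequence $w$ and $\nabla w$ are bounded in $L^2_{loc}$, while $w_s\to0$ in $L^2_{loc}$. So the limit of the measures
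\[
w^{p+1}\d y\d s=(t_0-t)^{\frac{m-n-2}{2}}v_i^{p+1}\d x\d t
\]
is invariant under translations in $s$. This means that parabolic dilation by $\sigma$ about $X_0$ multiplies the $\beta$-measure of subsets of $\{t<t_0\}$ by $\sigma^{n+2-m}$, which is the second equation in \eqref{homog}. The first is immediate, and the invariance of $\Sigma$ follows from Lemma \ref{limits}b).

Identity \eqref{ws} remains true with $w,s,\rho,\Lop$ replaced by $v,t,1,\Delta$. This proves the statement about translations in time.

b) Let $(x_1,t_1)\in G$. Subtracting the equations \eqref{homog} for this centre and for the origin, we see that $\la x_1,\nabla\ra+2t_1\partial_t$ annihilates $V$ and $\beta$ in $\{t<t_1\}$. Both are homogeneous about the origin. Hence, for every $\sigma>0$, they are annihilated by $\la x_1,\nabla\ra+2\sigma t_1\partial_t$ in $\{t<\sigma^2t_1\}$. Comparing two small values of $\sigma$, we conclude that $\la x_1,\nabla\ra$ and $t_1\partial_t$ separately annihilate $V$ and $\beta$ in $\{t<0\}$. In this half-space $V$, $\beta$ and $\Sigma$ are therefore invariant under translations along $L$.

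If some $t_1$ is negative, then they are also independent of time. As $(x_1,t_1)\in\Sigma$ and $x_1\in L$, we get $L\times(-\infty,0)\subset\Sigma$.

Suppose now that $l=\dim L>n-m$. Write $Q_a^-=Q_a\cap\{t<0\}$. For $R\geq2a$ the cylinder $Q_R^-$ contains at least $c(R/a)^l$ disjoint translates of $Q_a^-$ along $L$. By Lemma \ref{limits}a),
\[
\int_{Q_a^-}V_t^2\leq C(a)R^{n-m-l}\longrightarrow0\quad\mbox{as}\quad R\to\infty .
\]
So $V_t=0$ in $\{t<0\}$. Using translations in time as well, we find in the same way that $\int_{Q_a^-}V^{p+1}\leq C(a)R^{n-m-l}$. Thus $V=0$ in $\{t<0\}$.

Since $0\in\Sigma$, Lemma \ref{limits}c) shows that $\beta\neq0$ in $\{t<0\}$. By Lemma \ref{limits}b) there is a point $(x_2,t_2)\in\Sigma$ with $t_2<0$. Then $\Sigma$ contains all the points $\big(x_2\sqrt{t/t_2}+\xi,\,t\big)$ with $t<0$ and $\xi\in L$. This contradicts Lemma \ref{limits}d). Hence $l\leq n-m$, and $l\leq d$ because $l$ is an integer.
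\end{proof}

\begin{proof}[Proof of Proposition \ref{integr}]
The function $\psi=\log D$ is nonnegative, and its norm in every $L^a(Q_1)$, $a<\infty$, is bounded in terms of $a$ and $K$. It satisfies $\psi_t-\Delta\psi\geq|\nabla\psi|^2+pv^{p-1}$. We multiply by $\phi^2$, where $\phi\in C^1_c(Q_1)$, and use $2\phi\la\nabla\psi,\nabla\phi\ra\leq\phi^2|\nabla\psi|^2+|\nabla\phi|^2$ to get
\begin{equation}\label{hardy}
p\int v^{p-1}\phi^2\leq\int|\nabla\phi|^2-\int\psi\,\partial_t(\phi^2).
\end{equation}

Write $q=p+2\gamma-1$, so that $1\leq\gamma<\frac{p+1}2$. Take $\phi=v^\gamma\chi$, where $\chi\in C_c^\infty(Q_1)$, $0\leq\chi\leq1$ and $\chi=1$ in $Q_{1/2}$. Then
\[
\int|\nabla\phi|^2=\int|\nabla v^\gamma|^2\chi^2-\int v^{2\gamma}\chi\Delta\chi .
\]
Testing the equation for $v$ with $v^{2\gamma-1}\chi^2$ yields
\[
\frac{2\gamma-1}{\gamma^2}\int|\nabla v^\gamma|^2\chi^2=\int v^q\chi^2+\frac1{2\gamma}\int v^{2\gamma}(\partial_t+\Delta)\chi^2 .
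\]
Inserting both identities into \eqref{hardy} we arrive at
\[
\Big(p-\frac{\gamma^2}{2\gamma-1}\Big)\int v^q\chi^2\leq C\int_{Q_1}v^{2\gamma}(1+\psi)+2\gamma\int\psi\,v^{2\gamma-1}|v_t|\chi^2 .
\]
The coefficient on the left is at least $p-\gamma>0$. The first term on the right is bounded by H\"older's inequality, because $2\gamma<p+1$. Since $2(2\gamma-1)<q$, the same inequality bounds the second term by
\[
2\gamma\,\|v_t\|_{L^2}\|\psi\|_{L^a}\Big(\int v^q\chi^2\Big)^{\frac{2\gamma-1}q},\qquad\frac1a=\frac12-\frac{2\gamma-1}q>0 .
\]
The power $\frac{2\gamma-1}{q}$ is less than one, and the result follows.
\end{proof}

Proposition \ref{cover} needs some preparation. For $v\leq\bar v$ in $\CM$ the gap $D=\bar v-v\geq0$ satisfies
\[
D_t-\Delta D=\bar v^p-v^p\geq pv^{p-1}D\geq0 .
\]
Comparison with the Dirichlet heat kernel of $B_{2R}(x)$ gives
\begin{equation}\label{heat}
\inf_{B_R(x)}D(\cdot,t_2)\geq cR^{-n}\int_{B_R(x)}D(\cdot,t_1)\quad\mbox{whenever}\quad\frac{R^2}4\leq t_2-t_1\leq2R^2,
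\end{equation}
for $|x|<1$, $R\leq1$ and $t_1,t_2\in(-4,4)$. We measure the gap in the \emph{future} of $X=(x,t)$ by
\[
h(X,r)=r^{-n}\int_{B_r(x)}D(\cdot,t+r^2).
\]

\begin{lem}\label{step}
There is $C_0=C_0(n)\geq1$ with the following property. For all $\eta\in(0,\frac14)$ and $K>1$ there is $\delta\in(0,1)$ such that, if $v\leq\bar v$ belong to $\CM$, $r\leq\delta$, and $G\subset Q_1$ is a set of diameter at most $2r$ whose points satisfy
\begin{equation}\label{good1}
r_v(X)\leq\delta r,\qquad\int_{|s+2\log r|<1/\delta}\W_X(s)\d s\leq\delta,
\end{equation}
then $G$ can be covered by $C_0\eta^{-d-2}$ cylinders of radius $\eta r$. Here $\W_X$ refers to $v$. If the points of $G$ also satisfy
\begin{equation}\label{good2}
0<h(X,r)\leq K\,h(X,\eta r),
\end{equation}
then $C_0\eta^{-d}$ cylinders suffice.
\end{lem}

\begin{proof}
We start with a consequence of \eqref{good2}. Let $Z=(x,t+3\eta^2r^2)$. By \eqref{heat} with $R=2\eta r$ and $t_1=t+\eta^2r^2$, we have $D\geq c\,h(X,\eta r)$ in $Q_{\eta r}(Z)$. By \eqref{heat} with $R=r$ and $t_2=t+r^2$, the mean of $D$ over $Q_{\eta r}(Z)$ is at most
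\[
C\eta^{-n}h(X,r)\leq CK\eta^{-n}h(X,\eta r).
\]
Together with Lemma \ref{GK}a), this allows us to apply Proposition \ref{integr} to $v^{Z,\eta r}$ and the rescaled gap divided by $c\,h(X,\eta r)$. We obtain
\begin{equation}\label{window}
\int_{Q_{1/2}}\big(v^{Z,\eta r}\big)^q\leq C(q,\eta,K)\quad\mbox{for}\quad p+1\leq q<2p .
\end{equation}

Suppose that the lemma fails for a sequence $\delta_i\to0$, with radii $r_i$ and sets $G_i$. Choose $X_i\in G_i$ whose time coordinate is within $r_i^2/i$ of the supremum over $G_i$, and rescale about $X_i$ by $r_i$. We get a blow-up sequence $(v_i)$. Along a subsequence the closures of the rescaled sets converge in the Hausdorff distance to a compact set $G\subset\overline{Q_2}\cap\{t\leq0\}$ containing the origin.

Let $X\in G$ be the limit of points $Y_i$ of the rescaled sets. By \eqref{good1}, $X\in\Sigma$ and $\Lambda_{Y_i}v_i\to0$ in $L^2_{loc}$ at times earlier than that of $X$. By Lemma \ref{GK}a), $(\Lambda_X-\Lambda_{Y_i})v_i\to0$ in $L^2_{loc}$. Hence $X$ is a centre. Proposition \ref{split}b) shows that
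\[
G\subset(L\cap\overline{B_2})\times[-4,0],\qquad l=\dim L\leq d .
\]
Thus $G$ is covered by $C(n)\eta^{-l-2}\leq C(n)\eta^{-d-2}$ open cylinders of radius $\eta$.

Assume \eqref{good2} in addition. If $G\subset\{t>-4\eta^2\}$, then $C(n)\eta^{-l}\leq C(n)\eta^{-d}$ cylinders cover $G$. Otherwise there is $(x,t)\in G$ with $t\leq-4\eta^2$. Then $L\times(-\infty,0)\subset\Sigma$, and this set contains $(x,t+3\eta^2)$. By \eqref{window}, the $v_i$ are bounded in $L^q$ near that point for every $q<2p$. Lemma \ref{limits}d) gives
\[
l\leq n-2p\alpha=n-m-2,
\]
that is, $l\leq d-2$. Again $C(n)\eta^{-d}$ cylinders cover $G$.

In each case the same open cylinders cover the rescaled $G_i$ for large $i$. This is a contradiction if $C_0\geq C(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
We prove b). Enlarge $C_0$ so that every set of diameter at most $2R$ can be covered by $C_0\eta^{-n-2}$ cylinders of radius $\eta R$. Fix $\eta\in(0,\frac14)$ with $2C_0\leq\eta^{-\theta/2}$, and put $\theta'=\theta/(2n+4)$. Define the integer $N\geq0$ by $\eta^{N+1}<2r\leq\eta^N$. In this proof constants may depend on $\theta$.

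Let $X=(x,t)$ belong to the set in b). There is a time $t_1$ with $|t_1-t|<r^2$ and $\int_{B_r(x)}D(\cdot,t_1)\geq\frac12r^{n+1}$. So \eqref{heat} with $R=\eta^N$ gives $h(X,\eta^N)\geq c\eta^N$. Next, \eqref{heat} with $R=1$, averaged over $t_2\in(t+2,t+3)$, gives $h(X,1)\leq C\int_{Q_{10}}\bar v\leq C$. Finally, \eqref{heat} with $R=\eta^i$ shows that each of the ratios
\[
\frac{h(X,\eta^i)}{h(X,\eta^{i+1})},\qquad i=0,\dots,N-1,
\]
is at least $c_1\eta^n$, with $c_1=c_1(n)\in(0,1)$. The product of these ratios is at most $C\eta^{-N}$. If $b$ of them exceed $K$, then
\[
K^b\leq C\big(c_1\eta^{n+1}\big)^{-N}.
\]
We choose $K=(c_1\eta^{n+1})^{-1/\theta'}$, so that $b\leq\theta'N+C$. Let $\delta$ be given by Lemma \ref{step} for these $\eta$ and $K$.

Call an index $i\in\{0,\dots,N-1\}$ \emph{good} for $X$ if $\eta^i\leq\delta$ and \eqref{good1}, \eqref{good2} hold at the radius $\eta^i$. The conditions $\eta^i\leq\delta$ and $r_v(X)\leq\delta\eta^i$ fail only for a bounded number of indices, at the beginning and at the end. The integral condition in \eqref{good1} fails for a bounded number of indices by Lemma \ref{GK}b), since the intervals of integration have bounded overlap. Hence at most $\theta'N+C$ indices are not good.

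Divide the points into at most $2^N$ classes according to their sets of good indices. Each class has diameter at most $2$. We subdivide it successively for $i=0,\dots,N-1$. A piece of diameter at most $2\eta^i$ splits into at most $C_0\eta^{-d}$ pieces of diameter at most $2\eta^{i+1}$ if $i$ is good, by Lemma \ref{step}. Otherwise it splits into at most $C_0\eta^{-n-2}$ such pieces. In the end the total number of pieces is at most
\[
2^NC_0^N\,\eta^{-dN-(n+2)(\theta'N+C)}\leq C\eta^{-(d+\theta)N}\leq Cr^{-d-\theta}.
\]
Each has diameter at most $4r/\eta$ and is covered by a bounded number of cylinders of radius $r$. This proves b).

For a) we omit condition \eqref{good2} and use the first conclusion of Lemma \ref{step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sheet}]
By Proposition \ref{split}a), $\beta=\beta_0\otimes{\rm d}t$ and $\Sigma=\Sigma_0\times\R$. Since $V=0$, Lemma \ref{limits} shows that $\Sigma_0$ is the support of $\beta_0$ and that
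\begin{equation}\label{ahlfors}
cr^{n-m}\leq\beta_0(B_r(x))\leq Cr^{n-m}\quad\mbox{for}\quad x\in\Sigma_0,\ r>0 .
\end{equation}
Suppose that $\beta\neq0$ and $0\notin\Sigma$. Let $z\neq0$ be a point of $\Sigma_0$ nearest to the origin. We will show that near $z$ the set $\Sigma_0$ is almost tangent to the sphere $|x|=|z|$, so that the cone over it is too large.

\medskip\noindent\emph{The Rellich-Pohozaev identity.}
Fix $\vartheta\in C_c^\infty(\R)$ with $\vartheta\geq0$ and $\int\vartheta=1$. Testing the equation with $v_i\chi(x)\vartheta(t)$ and using $v_i\to0$, we see that $\int|\nabla v_i|^2\vartheta\d t$ converges weakly to $\beta_0$. Along a subsequence, therefore, $\int\nabla v_i\otimes\nabla v_i\,\vartheta\d t$ converges weakly to $\A\beta_0$, where $\A(x)$ is a symmetric nonnegative matrix of trace one.

Now test the equation with $\la\nabla v_i,\Phi\ra\vartheta$, where $\Phi(x)$ is a smooth vector field with compact support. As $\partial_tv_i\to0$, in the limit we obtain
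\begin{equation}\label{poho}
\int{\rm tr}(\A\nabla\Phi)\d\beta_0=\frac1m\int\nabla\cdot\Phi\d\beta_0 .
\end{equation}
By \eqref{ahlfors}, this extends to fields with Gaussian decay. Put
\[
y=x-z,\qquad g=\e^{-|y|^2/4r^2},\qquad H(r)=r^{m-n}\int g\d\beta_0 .
\]
The choices $\Phi=yg$ and $\Phi=zg$ in \eqref{poho} give
\[
rH'(r)=\frac m2\,r^{m-n-2}\int\la\A y,y\ra g\d\beta_0,\qquad\int\la z,y\ra g\d\beta_0=m\int\la\A z,y\ra g\d\beta_0 .
\]
Thus $H$ is nondecreasing, and it is bounded by \eqref{ahlfors}. So $rH'(r)\to0$ along some sequence of radii $r\to0$. By the Cauchy-Schwarz inequality,
\[
r^{m-n-1}\Big|\int\la z,y\ra g\d\beta_0\Big|\leq C|z|\big(H(r)\,rH'(r)\big)^{1/2}.
\]
Moreover $|x|^2-|z|^2=2\la z,y\ra+|y|^2$, and $\int|y|^2g\d\beta_0\leq Cr^{n-m+2}$. Along our sequence of radii we conclude that
\begin{equation}\label{flat}
r^{m-n-1}\int\big(|x|^2-|z|^2\big)g\d\beta_0\longrightarrow0 .
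\end{equation}

\medskip\noindent\emph{Counting.}
The integrand in \eqref{flat} is nonnegative on $\Sigma_0$. Fix $\eta\in(0,1)$. If a point $x\in\Sigma_0\cap B_r(z)$ had $|x|>|z|+\eta r$, then by \eqref{ahlfors} the ball $B_{\eta r/2}(x)$ would contribute at least $c|z|\eta^{n-m+1}$ to the expression in \eqref{flat}. Hence there is a radius $r<\min(|z|,\frac14)$ with
\[
\Sigma_0\cap B_r(z)\subset\{|z|\leq|x|\leq|z|+\eta r\}.
\]
By \eqref{ahlfors}, this set contains at least $c\eta^{m-n}$ points that are $\eta r$-separated. Multiply them by each of the factors $1+3k\eta r/|z|$, where $k$ is an integer with $0\leq k\leq\frac1{3\eta}$. The $k$-th family lies in the shell
\[
|z|+3k\eta r\leq|x|\leq|z|+(3k+2)\eta r .
\]
In this way we obtain at least $c\eta^{m-n-1}$ points $\xi\in B_{3r}(z)$ that are $\eta r$-separated.

Let $\bar\beta$ and $\bar\Sigma$ be the limit objects of $(\bar v_i)$. Since $v_i\leq\bar v_i$, we have $\Sigma_0\times\R\subset\bar\Sigma$. By Proposition \ref{split}a), $\bar\Sigma\cap\{t<0\}$ is invariant under parabolic dilations about the origin. So $\{\xi\}\times(-\infty,0)\subset\bar\Sigma$ for each of our points $\xi$. The cylinder $Q_{4r}((z,-1))$ therefore contains at least $c\eta^{m-n-3}$ disjoint cylinders of radius $\eta r/2$ centred on $\bar\Sigma$. Parts a) and b) of Lemma \ref{limits}, applied to $\bar\beta$, give
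\[
c\,\eta^{m-n-3}(\eta r)^{n+2-m}\leq Cr^{n+2-m}.
\]
This is false for small $\eta$.
\end{proof}

\section{Discussion}
The bound $d$ cannot be lowered when $m\notin\N$. Put $k=\lceil m\rceil$. Then $p_S(k)<p<p_S(k-1)$, so $p$ lies below the Joseph-Lundgren exponent of dimension $k$. By \cite{GV} there is a positive global weak solution $U$ in $\R^k$, with bounded datum $g$, which is classical except at one point $(0,T)$, where it is unbounded. The function $\Psi(U)=(U^{1-p}+\ve)^{-1/(p-1)}$ is a bounded supersolution, because $\Psi$ is concave and $\Psi'(U)U^p=\Psi(U)^p$. For any $\lambda<1$ and small $\ve$ its datum lies above $\lambda g$. Hence $T_c=\infty$. Adding $d$ dummy variables we obtain a minimal continuation in $\R^n$ whose singular set contains a $d$-dimensional plane.

Monotonicity of the approximation cannot be dropped either. For the same $k$, the positive radial steady states in $\R^k$ are bounded in $L^{p+1}_{loc}$ and converge to the singular steady state as their maxima tend to infinity. As a function on $\R^n\times\R$, this limit has a singular set of dimension $d+2$. Our theorem says that such a state cannot be reached from below during a time interval.

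Some questions are left open. When $m$ is an integer, the Liouville theorem for \eqref{eq:OU} still holds in dimension $k=m$, which suggests that the optimal bound is $d-1$. Our argument does not exclude concentration of energy along a $d$-dimensional set at a single time. When $d\geq2$, the estimate for $\mathcal T$ gives no information, and regularity at almost all times would require a Sard-type argument. When $d=0$, we do not know whether $S$ is discrete, as the radial theory suggests. Lastly, we have not considered singularities on $\partial\Omega$.

\section*{Appendix}
We prove Lemma \ref{GK} by the method of Giga and Kohn \cite{GK85,GK87}, with a cut-off. Let $\chi$ be a cut-off function in space-time. Testing the equation with $v\chi^2$ and $v_t\chi^2$ shows that for any solution in $Q_{2r}(X)$
\begin{equation}\label{A.1}\tag{A.1}
r^{m-n-2}\int_{Q_r(X)}\big(|\nabla v|^2+r^2v_t^2\big)\leq C\big(a+a^{\frac2{p+1}}\big),\qquad a=r^{m-n-2}\int_{Q_{2r}(X)}v^{p+1}.
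\end{equation}
In particular, for $v\in\CM$ the integral of $v^2+v^{p+1}+|\nabla v|^2+v_t^2$ over $Q_6$ is at most $C$.

Let $w$ be the function $v$ in the similarity variables about a point of $Q_4$, for $s\geq-1$. Put $\zeta(y,s)=\zeta_0(\e^{-s/2}y)$, where $\zeta_0\in C_c^\infty(B_2)$, $0\leq\zeta_0\leq1$ and $\zeta_0=1$ in $B_1$. With $e(w)=\frac12|\nabla w|^2+\frac\alpha4w^2-\frac1{p+1}w^{p+1}$ define
\[
E=\int e(w)\zeta\rho,\qquad I=\int w^2\zeta\rho,\qquad J=\int w^{p+1}\zeta\rho .
\]
Integration by parts gives
\begin{equation}\label{A.2}\tag{A.2}
E'=-\int w_s^2\zeta\rho+R_1,\qquad\frac12I'=-2E+\frac{p-1}{p+1}J+R_2,
\end{equation}
where
\[
R_1=\int\big(e(w)\zeta_s-w_s\la\nabla w,\nabla\zeta\ra\big)\rho,\qquad R_2=\frac12\int w^2(\zeta_s+\Lop\zeta)\rho .
\]
These two integrands vanish unless $|y|\geq\e^{s/2}$, and there $\rho\leq\exp(-\e^s/4)$. Returning to the original variables costs only powers of $\e^s$. So the bound in $Q_6$ gives $\int_\sigma^\infty(|R_1|+|R_2|)\leq C\e^{-\sigma}$ for $\sigma\geq-1$.

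Set $\mathcal E=E(\sigma)^++\int_\sigma^\infty(|R_1|+|R_2|)$. Then $E\leq\mathcal E$ for $s\geq\sigma$. By Jensen's inequality $J\geq I^{(p+1)/2}$, so $\tilde I=I-2\int_s^\infty|R_2|$ satisfies
\[
\tilde I'\geq-4\mathcal E+c\,(\tilde I^+)^{\frac{p+1}2}.
\]
Since $\tilde I$ is finite for all $s\geq\sigma$, it never exceeds $C\mathcal E^{2/(p+1)}$. This bounds $I$. Integrating the second identity in \eqref{A.2} over unit intervals we bound $J$ in the mean. As $-E\leq J$, the first identity then bounds the dissipation. Altogether,
\begin{equation}\label{A.3}\tag{A.3}
\sup_{s\geq\sigma}\int_s^{s+1}J+\int_\sigma^\infty\!\!\int w_s^2\zeta\rho\leq C(n,p)\big(\mathcal E+\mathcal E^{\frac2{p+1}}\big).
\end{equation}
For a bounded solution in $\R^n$ the same proof applies with $\zeta\equiv1$ and $R_1=R_2=0$. In the local setting, averaging the first identity in \eqref{A.2} shows that for $\sigma\geq0$
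\begin{equation}\label{A.4}\tag{A.4}
\mathcal E\leq C\int_{\sigma-1}^\sigma\int\big(|\nabla w|^2+w^2\big)\zeta\rho+C\e^{-\sigma}.
\end{equation}

\medskip\noindent\emph{Parts a) and b).}
For $\sigma=0$ we have $\mathcal E\leq C$, and \eqref{A.3} gives b). For $r\leq\frac14$, apply \eqref{A.3} about the point $(x,t+8r^2)$. The cylinder $Q_{2r}(X)$ corresponds to a subset of $\{|y|\leq1\}$ and to an interval of $s\geq0$ of length $\log3$. Hence $\int_{Q_{2r}(X)}v^{p+1}\leq Cr^{n+2-m}$, and \eqref{A.1} gives a). For $r>\frac14$, part a) follows from the bound in $Q_6$.

\medskip\noindent\emph{Part c).}
We rescale by $r/10$ and use a). It then suffices to find, for each $M$, numbers $\kappa,\ve\in(0,1)$ such that
\[
v\in\CM,\quad\int_{B_{10}\times(-100,-\kappa^2)}v^{p+1}\leq\ve\qquad\Longrightarrow\qquad r_v(0)\geq\kappa/4 .
\]
Take $\sigma\geq1$ and $\kappa^2=\e^{-\sigma}/10$. For base points in $Q_{2\kappa}$, the integral in \eqref{A.4} involves only times earlier than $-6\kappa^2$. By \eqref{A.1},
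\[
\mathcal E\leq C(\sigma)\,\ve^{\frac2{p+1}}+C\e^{-\sigma}.
\]
Given $\ve_1>0$, choose first $\sigma$ large and then $\ve$ small. For $Y=(y,\tau)\in Q_\kappa$ and $\ell\leq\kappa/2$, inequality \eqref{A.3} about $(y,\tau+2\ell^2)$ then gives
\begin{equation}\label{A.5}\tag{A.5}
\ell^{m-n-2}\int_{Q_\ell(Y)}v^{p+1}\leq\ve_1 .
\end{equation}

Let $Y$ maximise ${\rm dist}(Y,\partial Q_\kappa)^\alpha v(Y)$ over $\overline{Q_\kappa}$, and suppose that the maximum is at least $2^\alpha$. Then $\ell=v(Y)^{-1/\alpha}$ is at most $\frac12{\rm dist}(Y,\partial Q_\kappa)$. The solution $v^{Y,\ell}$ is therefore bounded by $2^\alpha$ in $Q_1$, and it equals $1$ at the origin. Interior H\"older estimates give $\int_{Q_1}(v^{Y,\ell})^{p+1}\geq c(n,p)$, which contradicts \eqref{A.5} if $\ve_1$ is small. So the maximum is below $2^\alpha$, and $v\leq(4/\kappa)^\alpha$ in $Q_{\kappa/2}$. \qed

\end{document}
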